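\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\topo}{\mathrm{top}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\DD}{\mathcal{D}}

\newtheorem{mainthm}{\sc Theorem}
\newtheorem{maincor}[mainthm]{\sc Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem*{qu*}{Question}

\title{On the entropy of Hamiltonian pseudo-rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\CP^n$, $n\geq 2$, carries smooth Hamiltonian diffeomorphisms with exactly $n+1$ periodic points and positive metric entropy. This disproves the conjecture that Hamiltonian pseudo-rotations have zero topological entropy. The examples are limits of conjugates of a rotation whose angle can be any Brjuno number. That condition is sharp: using Floer barcodes, we prove that for every other irrational angle the entropy vanishes. As applications, we obtain convex hypersurfaces in $\R^{2d}$ and Finsler metrics on $S^d$, $d\geq 3$, arbitrarily close to the round ones, that have finitely many closed orbits and positive topological entropy.
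\end{abstract}

\maketitle

\section{Introduction and main results}
A basic question about a Hamiltonian diffeomorphism $\psi$ of a closed symplectic manifold is how much of its complexity is recorded by its periodic orbits, and by the Floer theory built from them. On surfaces, the topological entropy $h_{\topo}(\psi)$ is recorded completely. Katok, \cite{Katok80}, showed that positive entropy forces horseshoes, and with them exponentially many periodic points. Building on this, \c{C}ineli, Ginzburg, and G\"urel, \cite{CGG_barcode}, and Meiwes, \cite{Meiwes}, proved the first and the second of the identities
\begin{align}\label{surface}
\hbar(\psi)=h_{\topo}(\psi)=\sup_{(L_0,L_1)}\hbar(\psi;L_0,L_1).
\end{align}
Here the absolute and the relative \textit{barcode entropy} are the exponential growth rates of the number of bars that are not too short in the Floer barcode of $\psi^k$ and of the pair of Lagrangians $(L_0,\psi^{-k}(L_1))$, respectively; see \cite{CGGM_survey} for a survey. In dimension at least six the first identity can fail, by examples of \c{C}ineli, \cite{Cineli}, on products with irrational tori. These examples have hypersurfaces of fixed points.

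The extreme test for the question is provided by maps with only finitely many periodic points. A \textit{pseudo-rotation} of $\CP^n$ is a Hamiltonian diffeomorphism with exactly $n+1$ periodic points, the least possible number. Such maps can be ergodic, \cite{AK,LRS}, but they share many features with true rotations. If the rotation vector is exponentially Liouville, then a sequence of iterates converges uniformly to the identity, and the entropy vanishes. This is due to Bramham, \cite{Bramham}, for the disk, and to Ginzburg and G\"urel, \cite{GG}, for $\CP^n$; see also \cite{AFLXZ,JS}. With no arithmetic assumption, the iterates return close to the identity in the spectral norm $\gamma$, \cite{GG}, and the barcode entropy vanishes, \cite{CGG_growth}. It has been conjectured that
\begin{center}
\textit{every Hamiltonian pseudo-rotation has zero topological entropy,}
\end{center}
see the introductions of \cite{CGG_growth} and \cite{Cineli}. The latter also asks whether any closed symplectic manifold admits a Hamiltonian diffeomorphism with finitely many periodic points and positive entropy.

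In this article we show that the conjecture fails in every dimension greater than two. For pseudo-rotations with a single frequency we determine exactly when it fails. Throughout, manifolds are connected and diffeomorphisms are $C^\infty$ smooth. We write $\TT=\R/\Z$, and $h_{\vol}$ for the metric entropy with respect to the normalized symplectic volume. An irrational number $\alpha$, whose continued fraction convergents have denominators $q_\nu$, is a \textit{Brjuno number} if
$$\sum_{\nu}\frac{\log q_{\nu+1}}{q_\nu}<\infty.$$
All Diophantine numbers, and hence almost all numbers, are Brjuno.

\subsection{Pseudo-rotations with positive entropy}
\begin{mainthm}\label{thm:main}
Let $(M,\omega)$ be a closed symplectic manifold of dimension at least four with an effective Hamiltonian circle action $(R_t)_{t\in\TT}$, and let $\alpha$ be a Brjuno number. Then there exists $\psi\in\Ham(M,\omega)$ such that
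\begin{enumerate}[(i)]
\item $h_{\topo}(\psi)\geq h_{\vol}(\psi)>0$;
\item the periodic points of $\psi$ are the fixed points of the action, and $\psi=R_\alpha$ near them;
\item $\psi$ is a limit of maps $h_jR_\alpha h_j^{-1}$, $h_j\in\Ham(M,\omega)$, both in the $C^\infty$ topology and in the Hofer distance.
\end{enumerate}
For fixed $M$ and $\alpha$, the entropy $h_{\vol}(\psi)$ can be made arbitrarily large.
\end{mainthm}
The action $[z_0:e^{2\pi it}z_1:\dots:e^{2\pi int}z_n]$ on $\CP^n$ has $n+1$ fixed points, and every toric manifold has a circle action with isolated fixed points. Hence we obtain the following.
\begin{maincor}\label{cor:PR}
For every $n\geq2$ there are pseudo-rotations of $\CP^n$ with positive metric entropy, all of whose iterates are non-degenerate. Every closed toric symplectic manifold of dimension at least four has a Hamiltonian diffeomorphism with finitely many periodic points and positive metric entropy.
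\end{maincor}
By Katok's theorem, the restriction on the dimension is necessary.
\begin{rem}\label{rem:barcode}
Let $\|t\|$ be the distance from $t$ to $\Z$. By (iii), the Hofer norm of $\psi^k$ is at most a constant times $\|k\alpha\|$, so the iterates of $\psi$ form a totally bounded set. As in \cite{CGG_growth}, the stability of barcodes then implies that the number of bars longer than a given $\epsilon>0$ is bounded in $k$. Thus both outer terms of \eqref{surface} vanish whenever they are defined; compare the question on higher dimensions in \cite[\S 1.1]{Meiwes}.
\end{rem}

\subsection{The spectral norm of iterates and the Brjuno condition}
In the opposite direction, positive entropy limits how well the iterates of any Hamiltonian diffeomorphism can approximate the identity. The limit is again a Brjuno condition.
\begin{mainthm}\label{thm:rigid}
Let $\psi$ be a Hamiltonian diffeomorphism of infinite order of a closed monotone symplectic manifold. Assume that
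\begin{align}\label{divergent}
\sum_j\frac1{k_j}\log^+\frac1{\gamma(\psi^{k_j})}=\infty
\end{align}
for an increasing sequence of positive integers with $k_{j+2}\geq2k_j$. Then, for every non-atomic invariant probability measure $\mu$, a subsequence of $\psi^{k_j}$ converges to the identity in $\mu$-measure. In particular, $h_{\topo}(\psi)=0$, and $\psi$ is not mixing with respect to the volume.
\end{mainthm}
We say that a pseudo-rotation of $\CP^n$ has \textit{frequency} $\alpha$ if all eigenvalues of its differential at the fixed points are integer powers of $e^{2\pi i\alpha}$.
\begin{maincor}\label{cor:iff}
Let $n\geq2$ and let $\alpha$ be irrational. There is a pseudo-rotation of $\CP^n$ with frequency $\alpha$ and positive topological entropy if and only if $\alpha$ is a Brjuno number.
\end{maincor}
\begin{rem}
The results of \cite{GG,JS} give uniform convergence to the identity, but they require $\gamma(\psi^{k_j})$ to be exponentially small in $k_j$. For the disk, rigidity under the non-Brjuno condition was proved by Avila, Fayad, Le Calvez, Xu, and Zhang, \cite{AFLXZ}. Their proof uses that in dimension two fast growth of derivatives produces hyperbolic periodic points. By Theorem~\ref{thm:main}, this is false in higher dimensions.
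\end{rem}

\subsection{Examples near the identity, convex hypersurfaces, and Finsler metrics}
If we are free to choose $\alpha$, the construction can be made perturbative. It then applies to classical Hamiltonian flows.
\begin{mainthm}\label{thm:flows}
\leavevmode
\begin{enumerate}[(a)]
\item For $M$ as in Theorem \ref{thm:main}, every $C^\infty$-neighbourhood of the identity contains a map $\psi$ that satisfies (i)--(iii) for some Brjuno number $\alpha$.
\item For $d\geq3$ there are strictly convex hypersurfaces in $\R^{2d}$, arbitrarily $C^\infty$-close to the round sphere, that have exactly $d$ closed characteristics and whose Reeb flow has positive topological entropy.
\item For $d\geq3$ there are (non-reversible) Finsler metrics on $S^d$, arbitrarily $C^\infty$-close to the round metric, that have exactly $2\lceil d/2\rceil$ prime closed geodesics and whose geodesic flow has positive topological entropy.
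\end{enumerate}
\end{mainthm}
The numbers of closed orbits are those of an irrational ellipsoid and of Katok's metrics, \cite{Katok73,Ziller}.

All our examples have resonant eigenvalues, and none is ergodic. The following is not settled here.
\begin{qu*}
Can a pseudo-rotation of $\CP^n$ with positive entropy have a non-resonant fixed point? Can it be mixing?
\end{qu*}

\textbf{Idea of proofs.}
The map in Theorem \ref{thm:main} is a limit of conjugates of a rotation, as in the method of Anosov and Katok, \cite{AK}, but the angle stays fixed. Along suitable orbits, the $j$-th conjugate acts on a transverse disk alternately by a map $u_j$ with large derivative and by $u_j^{-1}$. We insert tiny maps $\chi_l$ between these factors. This destroys the cancellations, and produces a word $u_{j+1}=\cdots u_j\chi_2u_j^{-1}\chi_1u_j$ whose derivative grows at almost the full rate. Its inverse is also a tiny perturbation of an alternating word. So we can undo $u_{j+1}$ further along the orbit, and the new map is still conjugate to the rotation. An insertion of size $\epsilon$ costs about $\log(1/\epsilon)$ in growth, and the Brjuno condition makes the total cost per unit time finite.

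Averaging over inserted rotations to obtain growth is an idea of Herman, \cite{Herman83}, see also \cite{AB}. Multiscale constructions of this kind are known for linear cocycles, \cite{Young,WY}. Herman also used cocycles over a rotation to build a minimal, non-Hamiltonian diffeomorphism with positive entropy, \cite{Herman81}.

For Theorem \ref{thm:rigid}, we close up orbit segments of length $k$ by an auxiliary map and bound the energy of the Floer cylinders asymptotic to the resulting orbits. This follows the crossing energy arguments of \cite{GG,CGG_barcode,Meiwes}, but the role of hyperbolicity is taken by the least singular value of the linearized orbit equation. A determinant estimate, modelled on the log-H\"older continuity of the density of states, \cite{CS}, shows that this singular value is rarely small.

\textbf{Plan of the paper.}
Section \ref{sec:prelim} collects the background material. Theorem \ref{thm:main} is proved in Section \ref{sec:construction}. Section \ref{sec:rigid} contains the proofs of Theorem \ref{thm:rigid} and Corollary \ref{cor:iff}, and Section \ref{sec:flows} that of Theorem \ref{thm:flows}.

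\section{Preliminaries on rotations and barcodes}\label{sec:prelim}
We write $\phi_F^t$ for the flow of a Hamiltonian $F$, with the convention $\omega(X_F,\cdot)=-dF$, and $\phi_F=\phi^1_F$. A Hamiltonian diffeomorphism is said to be supported in a set if it has a generating Hamiltonian supported there. The letters $C$ and $C_r$ denote constants that may change from line to line.

\subsection{The local model}\label{sec:model}
For $n\geq2$ let
$$Z=X\times\CC,\qquad X=\TT\times\R\times\R^{2n-4}.$$
We write points of $Z$ as $(x,y)$, with $x=(\theta,w)$ and $w=(I,w')$, and let $\mathrm{pr}:Z\to X$ be the projection. We equip $Z$ with the flat metric and the form $dI\wedge d\theta+\omega_{\mathrm{st}}$. The function $I$ generates the circle action $R_t$ that adds $t$ to $\theta$, on $X$ as well as on $Z$. Let $D(\rho)\subset\CC$ be the closed disk of radius $\rho$ around $0$.

An effective Hamiltonian circle action on $M^{2n}$ has free orbits. By the equivariant normal form, \cite{GS}, a neighbourhood of such an orbit is equivariantly symplectomorphic to a neighbourhood of $\TT\times\{0\}$ in $Z$. The scaling
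\begin{align}\label{scaling}
(\theta,I,w',y)\mapsto(\theta,s^2I,sw',sy)
\end{align}
commutes with $R_t$ and multiplies the symplectic form by $s^2$. Therefore every compactly supported construction in $Z$ can be transplanted to $M$.

We will use two elementary facts. First, for compactly supported functions $\beta:X\to[0,1]$ and $f:\CC\to\R$, the time-one map of $\beta(x)f(y)$ is
\begin{align}\label{product}
(x,y)\mapsto\big(\phi_\beta^{f(y)}(x),\phi_f^{\beta(x)}(y)\big).
\end{align}
It equals $\id\times\phi_f$ where $\beta=1$ and the identity where $\beta=0$, and it moves $x$ by at most $\|d\beta\|_{C^0}\|f\|_{C^0}$. Second, let $F_j$ be functions supported in a fixed compact set, with $\sum_j\|F_j\|_{C^r}<\infty$ for all $r$. By the chain rule, the isotopies $\phi^t_{F_1}\circ\dots\circ\phi^t_{F_j}$ and their Hamiltonians converge in $C^\infty$. The limit is a Hamiltonian isotopy, and it tends to the constant one if all these sums tend to zero.

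\subsection{Continued fractions}\label{sec:cf}
We recall some classical facts, see e.g.\ \cite{Herman79}. We have $q_{\nu+2}\geq2q_\nu$,
$$\frac1{2q_\nu}<\|q_{\nu-1}\alpha\|<\frac1{q_\nu},$$
and $\|i\alpha\|\geq\|q_{\nu-1}\alpha\|$ for $0<i<q_\nu$. A \textit{tower} of height $q$ is a family of disjoint open arcs $J,J+\alpha,\dots,J+(q-1)\alpha$, called its \textit{levels}. Its \textit{width} is the length $|J|$. Up to finitely many points, $\TT$ is the disjoint union of a tower of height $q_\nu$ and width $\|q_{\nu-1}\alpha\|$, and a tower of height $q_{\nu-1}$ and width $\|q_\nu\alpha\|$. Finally, if $E\subset\TT$ is a union of $c$ arcs, then the Denjoy--Koksma inequality gives, for all $\theta$,
\begin{align}\label{DK}
\#\{0\leq i<q_\nu\,|\,\theta+i\alpha\in E\}\geq q_\nu|E|-2c.
\end{align}

\subsection{Barcodes}\label{sec:barcodes}
This subsection is needed only in Section \ref{sec:rigid}. Let $M$ be closed and monotone. For a non-degenerate $\varphi\in\Ham(M,\omega)$, let $b_\epsilon(\varphi)$ be the number of bars of length greater than $\epsilon$ in the barcode of its Floer complex, with orbits of all free homotopy classes included, \cite{UZ,CGG_barcode}. The spectral norm $\gamma$ is a conjugation invariant norm that is bounded by the Hofer norm. We use the following facts.
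\begin{enumerate}[(B1)]
\item $b_\epsilon(\varphi)\leq\#\Fix(\varphi)$.
\item If $\gamma(\varphi^{-1}\varphi')<\delta$, then $b_{\epsilon+2\delta}(\varphi')\leq b_\epsilon(\varphi)$, \cite{KS}.
\item Suppose that, for some regular Floer data, there are $m$ periodic orbits such that every Floer cylinder of positive energy asymptotic to one of them has energy greater than $\epsilon$. Then $b_\epsilon(\varphi)\geq m/2$, \cite[Prop.~3.8]{CGG_barcode}.
\item There is $C>0$ such that every Floer cylinder $u:\R\times\R/k\Z\to M$ with energy $E(u)\leq1/C$ satisfies $|\partial_su|\leq CE(u)^{1/4}$. The constant depends only on $C^\infty$ bounds for the Hamiltonian and the almost complex structure, and not on the integer $k\geq1$; see \cite[\S1.5]{Salamon} and \cite[\S6]{CGG_barcode}.
\end{enumerate}

\section{Breaking cancellations along towers and the proof of Theorem \ref{thm:main}}\label{sec:construction}
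\subsection{Small perturbations and growth of derivatives}
For a compactly supported area-preserving diffeomorphism $u$ of $\CC$, put
$$\LL(u)=\int_\CC\log\|Du(y)\|\,dy.$$
Since $\|A^{-1}\|=\|A\|\geq1$ for $A\in\mathrm{SL}(2,\R)$, we have $\LL(u^{-1})=\LL(u)\geq0$. If $f\neq0$ is a compactly supported radial function, then $\phi_f^t$ twists some annulus, and $\LL(\phi^t_f)\to\infty$ as $t\to\infty$. The functional $\LL$ is subadditive. The next lemma says that a very small perturbation makes it almost additive.
\begin{lem}\label{lem:average}
There are universal constants $C_*$ and $C_r$ with the following property. Let $0<\delta\leq1/2$, $0<\rho\leq1-\delta$, and $0<\epsilon\leq\delta^2/10$. Let $u$ and $v$ be area-preserving diffeomorphisms that are the identity outside $D(1)$ and $D(\rho)$, respectively. Then there is a function $f$ supported in $D(\rho+\delta)$ such that $\|f\|_{C^r}\leq C_r\epsilon\delta^{-r}$ for all $r\geq 0$, and
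$$\LL(v\circ\phi_f\circ u)\geq\LL(u)+\LL(v)-C_*\log(1/\epsilon).$$
\end{lem}
\begin{proof}
Let $|\vartheta|\leq\epsilon$ and $a\in D(\epsilon)$. The motion $y\mapsto e^{i\vartheta}y+a$ is the time-one map of a vector field $i\vartheta y+a'$ with $|a'|\leq2\epsilon$. Its Hamiltonian is a quadratic polynomial with coefficients $O(\epsilon)$. Let $f$ be the product of this polynomial with a standard cut-off function that equals $1$ on $D(\rho+\delta/2)$ and is supported in $D(\rho+\delta)$. Then $f$ satisfies the stated bounds, and $\chi=\phi_f$ satisfies $\|D\chi\|\leq C$. Moreover, $\chi$ coincides with the motion on $D(\rho+\epsilon)$, and so $\chi(D(\rho+\epsilon))\supset D(\rho)$.

Put $z=\chi(y)$, $A=Dv(z)$, and $B=Du(u^{-1}(y))$. As all maps preserve area,
$$\LL(u)+\LL(v)-\LL(v\chi u)=\int_{D(1)}e(y)\,dy,\qquad e(y):=\log\frac{\|A\|\,\|B\|}{\|A\,D\chi(y)B\|}.$$
It suffices to show that for each $y$ the average of $e(y)$ over $(\vartheta,a)$ is at most $C\log(1/\epsilon)$. If $y\notin D(\rho+\epsilon)$, then $A=\id$ and $e(y)\leq C$.

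Let $y\in D(\rho+\epsilon)$, so that $D\chi(y)$ is the rotation by $\vartheta$. Let $\vartheta_0$ be the angle from the major axis of the ellipse $B(D(1))$ to the direction most expanded by $A$. Then
$$e(y)\leq-\log|\cos(\vartheta-\vartheta_0)|.$$
The right-hand side is non-negative, and $\vartheta_0$ depends only on $y$ and $z$. For fixed $y$, the substitution $(\vartheta,a)\mapsto(\vartheta,z)$ preserves Lebesgue measure, and $|z-y|\leq2\epsilon$. Integrating first over $\vartheta$, we find that the average of $e(y)$ is at most
$$4\sup_{\vartheta_0}\frac1{2\epsilon}\int_{-\epsilon}^{\epsilon}-\log|\cos(\vartheta-\vartheta_0)|\,d\vartheta\leq C\log(1/\epsilon).\qedhere$$
\end{proof}

\subsection{Nested towers}
We now choose the places where the perturbations will be made. The Brjuno condition is used only here.
\begin{lem}\label{lem:towers}
Let $\alpha$ be a Brjuno number. For $j\geq1$ there are finite unions $E_j\subset\TT$ of disjoint closed arcs, integers $K_j\geq2$, and numbers $0<\ell_j\leq\min\{10^{-j},1/K_j\}$ with the following properties.
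\begin{enumerate}[(i)]
\item $E_1$ is an arc disjoint from $E_1+\alpha$.
\item Let $J$ be a component of $E_{j+1}$, and $\hat J$ its open $\ell_j$-neighbourhood. There are integers $0=s_0<\dots<s_{K_j-1}$, depending on $J$, such that $\hat J+s\alpha$ is contained in $E_j$ if $s$ is one of the $s_i$, and is disjoint from $E_j$ for all other integers $0\leq s\leq s_{K_j-1}$. The arcs $\hat J+s_i\alpha$, for all $J$ and $i$, are pairwise disjoint.
\item The numbers $\kappa_j=K_j|E_{j+1}|/|E_j|\leq1$ satisfy $\prod_j\kappa_j\geq1/2$.
\item $\sum_j|E_j|\log(1/\ell_j)<\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
We first select a subsequence of denominators, in the manner of \cite{AFK}. Call an index $\nu$ a \textit{jump} if $q_{\nu+1}\geq q_\nu^4$, and call it \textit{good} if there is no jump $\nu'>\nu$ with $q_{\nu'}<q_\nu^4$. Jumps are good. Hence for every $\nu$ there is a good index $\nu'$ with $q_\nu\leq q_{\nu'}\leq q_\nu^4$.

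We define good indices $\nu_j$ inductively, and write $Q_j=q_{\nu_j}$ and $\bar Q_j=q_{\nu_j+1}$. Let $\nu_1$ be any good index with $Q_1\geq100$. Given $\nu_j$, let $\nu$ be the first index with $q_\nu\geq Q_j^4$. Either $\nu=\nu_j+1$, or $\nu-1$ is not a jump and $q_\nu<Q_j^{16}$. Taking $\nu_{j+1}=\nu'$, we get
\begin{align}\label{Q}
Q_j^4\leq Q_{j+1}\leq\bar Q_j^{64}.
\end{align}

Let $E_1$ be any closed arc of length $1/(2Q_1)$. It is disjoint from $E_1+i\alpha$ for $0<i<Q_1$, which gives (i). Assume that $E_j$ has been constructed, that it has $c_j\leq Q_j^2$ components, and that $|E_j|\geq1/(2Q_j)$. Write $\nu=\nu_{j+1}$ and $Q=Q_{j+1}$, and note that $c_j\leq\sqrt Q$. Take the two towers of heights $q_\nu$ and $q_{\nu-1}$ from \S\ref{sec:cf}, and cut them vertically through the endpoints of $E_j$. This gives at most $2c_j+2$ towers, with total width less than $2/Q$ and with at most $Q^2$ levels altogether. Each level is contained in $E_j$ or disjoint from it. By a \textit{group} we mean $K_j$ levels of one tower that are consecutive among its levels contained in $E_j$. We choose $K_j$ and a family of disjoint groups as follows.
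\begin{itemize}
\item If $\nu$ is not a jump, let $K_j=\lfloor\sqrt Q\rfloor$, and take as many groups as possible in each tower. The part of $E_j$ left uncovered has measure at most $2K_j/Q\leq 2Q^{-1/2}$.
\item If $\nu$ is a jump, let $K_j=\lceil Q|E_j|\rceil-2c_j$. By \eqref{DK} we can take one group in each tower of height $Q$, and we take no others. These towers have total measure $1-q_{\nu-1}\|q_\nu\alpha\|\geq1-Q^{-3}$. So the part of $E_j$ left uncovered has measure at most $2c_j/Q+Q^{-3}\leq3Q^{-1/2}$.
\end{itemize}
In both cases $2\leq K_j\leq Q|E_j|$. Put $\ell_j=Q^{-3}$. Discard the groups of width at most $2\ell_j$. From the lowest level of each remaining group remove an open arc of length $\ell_j$ at both ends, and let $E_{j+1}$ be the union of the resulting closed arcs. Then (ii) holds, $c_{j+1}\leq Q^2$, and
$$|E_j|\geq K_j|E_{j+1}|\geq|E_j|-3Q^{-1/2}-2\ell_jQ^2\geq|E_j|-4Q^{-1/2}.$$
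Thus $1\geq\kappa_j\geq1-8/Q_j$, which gives (iii). Also $|E_{j+1}|\geq\kappa_j/Q\geq1/(2Q)$, so the induction continues.

By \eqref{Q}, $\log(1/\ell_j)\leq192\log\bar Q_j$. Let $j\geq2$. If $\nu_j$ is a jump, then $|E_j|\leq1/Q_j$, and the $j$-th term in (iv) is at most $192\,Q_j^{-1}\log\bar Q_j$. These terms are summable by the Brjuno condition. Otherwise $|E_j|\leq2Q_j^{-1/2}$ and $\bar Q_j<Q_j^4$, so the term is at most $CQ_j^{-1/2}\log Q_j$. These terms are summable as well.
\end{proof}

\subsection{The sequence of conjugacies}
Fix the data of Lemma \ref{lem:towers}. By (iv), we can choose integers $r_j\geq3$ with $r_j\to\infty$ and
$$S:=\sum_jr_j|E_j|\log(1/\ell_j)<\infty.$$
Put $\epsilon_j=\ell_j^{r_j}$ and $W_j=\{|w|\leq1+2^{-j}\}$, and write $R=R_\alpha$. Fix $\varrho\geq2$, and let
$$\Omega=\TT\times\{|w|\leq\varrho\}\times D(1)\subset Z.$$
Let $h_j$ be a Hamiltonian diffeomorphism of $Z$ supported in $\Omega$, and $u_j$ a Hamiltonian diffeomorphism of $\CC$ supported in $D(1-2^{-j})$. We call the pair $(h_j,u_j)$ \textit{adapted to $E_j$} if for every component $J$ of $E_j$ there is an integer $p=p(J)\geq1$ such that $J+\alpha,\dots,J+p\alpha$ are disjoint from $E_j$, and
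\begin{align}\label{adapted}
h_j=\begin{cases}\id&\text{on }J\times W_j\times\CC,\\ \id\times u_j&\text{on }(J+p\alpha)\times W_j\times\CC.\end{cases}
\end{align}
We write $\psi_j=h_jRh_j^{-1}$. The essential point of the next lemma is that its constants do not depend on $h_j$ or $u_j$.
\begin{lem}\label{lem:step}
If $(h_j,u_j)$ is adapted to $E_j$, then there is a pair $(h_{j+1},u_{j+1})$ adapted to $E_{j+1}$ such that
\begin{enumerate}[(a)]
\item $\LL(u_{j+1})\geq K_j\big(\LL(u_j)-C_*\log(1/\epsilon_j)\big)$;
\item $\psi_{j+1}=\psi_j\circ\phi_{F_j}$, where $F_j$ is supported in $\Omega$ and $\|F_j\|_{C^r}\leq C_r\ell_j^{r_j-r}$ for all $r$;
\item the $C^0$-distance between $\mathrm{pr}\circ h_{j+1}^{-1}$ and $\mathrm{pr}\circ h_j^{-1}$ is at most $C\ell_j$.
\end{enumerate}
The constants depend only on $r$ and the dimension.
\end{lem}
\begin{proof}
Write $K=K_j$. Let $a_l=\id$ for even $l$ and $a_l=u_j$ for odd $l$, so that $a_{l+1}a_l^{-1}=u_j^{\pm1}$. Apply Lemma \ref{lem:average} successively $K-1$ times, with $\rho=1-2^{-j}$, $\delta=2^{-j-1}$, $\epsilon=\epsilon_j$, and $v=u_j^{\pm1}$. We obtain functions $f_1,\dots,f_{K-1}$ supported in $D(1-2^{-j-1})$, with $\|f_l\|_{C^r}\leq C_r\epsilon_j\ell_j^{-r}$, such that
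\begin{align}\label{word}
u_{j+1}:=(a_Ka_{K-1}^{-1})\,\phi_{f_{K-1}}\cdots\phi_{f_2}\,(a_2a_1^{-1})\,\phi_{f_1}\,a_1
\end{align}
satisfies (a). Put $f_K=0$ and $f_{2K-l}=-f_l$ for $1\leq l<K$.

Let $J$ be a component of $E_{j+1}$. For $0\leq i<K$, let $J_i$ be the component of $E_j$ that contains $\hat J+s_i\alpha$, and put
$$m_{2i}=s_i,\qquad m_{2i+1}=s_i+p(J_i).$$
Then $0=m_0<m_1<\dots<m_{2K-1}$, and by \eqref{adapted},
\begin{align}\label{marks}
h_j=\id\times a_l\quad\text{on }(\hat J+m_l\alpha)\times W_j\times\CC.
\end{align}
The arcs $\hat J+m\alpha$, for all $J$ and $0\leq m\leq m_{2K-1}$, are pairwise disjoint. Indeed, the most recent visit to $E_j$ of a point of such an arc lies in one of the disjoint arcs $\hat J+s_i\alpha$, and this determines $J$ and $m$. So we have one tower for each $J$.

Choose $\beta_J:X\to[0,1]$ with compact support in the interior of $\hat J\times W_j$, equal to $1$ on $J\times W_{j+1}$, and with $\|\beta_J\|_{C^r}\leq C_r\ell_j^{-r}$. For $1\leq l\leq2K-1$, let $\Gamma_l$ be the time-one map of $\beta_J(x)f_l(a_l(y))$. Since $a_{2K-l}=a_l$, we have $\Gamma_{2K-l}=\Gamma_l^{-1}$, and therefore $\Gamma_{2K-1}\cdots\Gamma_1=\id$. For $m\geq0$ put
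$$g_m=\Gamma_l\cdots\Gamma_1,\quad\text{where $l$ is the largest index with }m_l<m,$$
with the convention that $g_m=\id$ for $m\leq m_1$. Then $g_m=\id$ also for $m>m_{2K-1}$. Define $g:Z\to Z$ to be $R^mg_mR^{-m}$ over the level $\hat J+m\alpha$, for all $J$ and $0\leq m\leq m_{2K-1}$, and the identity elsewhere. This is a Hamiltonian diffeomorphism supported in $\Omega$. We set
$$h_{j+1}=h_j\circ g,\qquad p(J)=m_K.$$

Over $J\times W_{j+1}$ we have $g=\id$ and $\Gamma_l=\id\times a_l^{-1}\phi_{f_l}a_l$. Together with \eqref{word}, \eqref{marks}, and the disjointness of the levels, this shows that $(h_{j+1},u_{j+1})$ is adapted to $E_{j+1}$.

To prove (b), we compute $R^{-1}gRg^{-1}$. The rotation sends the top levels and the complement of the towers into the bottom levels and that complement, where $g=\id$. Hence $R^{-1}gRg^{-1}$ is the identity outside the towers, and it equals $R^mg_{m+1}g_m^{-1}R^{-m}$ over every level $\hat J+m\alpha$. Now $g_{m+1}g_m^{-1}$ is $\Gamma_l$ if $m=m_l$ with $l\geq1$, and the identity otherwise. So $R^{-1}gRg^{-1}$ is the time-one map of
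$$\sum_J\sum_{l=1}^{2K-1}\beta_J(R^{-m_l}x)\,f_l(a_l(y)),$$
a sum of functions with disjoint supports. By \eqref{marks}, conjugation by $h_j$ removes the maps $a_l$. Thus
$$\psi_j^{-1}\psi_{j+1}=h_j(R^{-1}gRg^{-1})h_j^{-1}=\phi_{F_j},\qquad F_j=\sum_J\sum_{l=1}^{2K-1}\beta_J(R^{-m_l}x)\,f_l(y),$$
and $\|F_j\|_{C^r}\leq C_r\epsilon_j\ell_j^{-r}$.

Finally, by \eqref{product}, each $\Gamma_l$ moves $x$ by at most $C\epsilon_j/\ell_j$. Hence $g^{-1}$ moves $x$ by at most $2KC\epsilon_j/\ell_j\leq2C\ell_j$. As $h_{j+1}^{-1}=g^{-1}h_j^{-1}$, this gives (c).
\end{proof}

\begin{prop}\label{prop:limit}
Let $(h_1,u_1)$ be adapted to $E_1$, and define $(h_j,u_j)$ by Lemma \ref{lem:step}. Then $\psi_j$ converges in $C^\infty$ to a diffeomorphism $\psi$ of $Z$ that has no periodic points and equals $R$ outside $\Omega$. With $W=\{|w|\leq1\}$, we have for all integers $T\geq1$,
\begin{align}\label{exponent}
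\frac1T\int_Z\log\|D\psi^T\|\,d\vol\geq\vol(W)\lambda,\qquad\lambda:=\tfrac12|E_1|\LL(u_1)-C_*S.
\end{align}
\end{prop}
\begin{proof}
By (b), $\sum_j\|F_j\|_{C^r}<\infty$ for all $r$, so the limit exists, see \S\ref{sec:model}. By (c), the maps $\mathrm{pr}\circ h_j^{-1}$ converge uniformly to a continuous map $\Pi:Z\to X$, and $\Pi\circ\psi=R\circ\Pi$. Since $\alpha$ is irrational, $\psi$ has no periodic points.

Let $\lambda_j=|E_j|\LL(u_j)$. By (a), $\lambda_{j+1}\geq\kappa_j\lambda_j-C_*|E_j|\log(1/\epsilon_j)$. With Lemma~\ref{lem:towers}~(iii), this gives $\lambda_j\geq\lambda$ for all $j$.

Let $B=\sup_j\sup_Z\log\|D\psi_j\|<\infty$. For all $z\in Z$ and $p\geq1$,
\begin{align}\label{blocks}
\log\|D\psi_j^p(z)\|\leq\frac1T\sum_{i=0}^{p-1}\log\|D\psi_j^T(\psi_j^i(z))\|+2TB.
\end{align}
To see this, cut $[0,p]$ at the integers of a given residue modulo $T$, apply the chain rule, and average over the residues. All terms are non-negative because symplectic matrices have norm at least $1$.

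Now let $J$ be a component of $E_j$, and $p=p(J)$. By \eqref{adapted}, $\psi_j^p=R^p\times u_j$ on $J\times W\times D(1)$. The sets
$$\psi_j^i(J\times W\times D(1))=h_j\big((J+i\alpha)\times W\times D(1)\big),$$
for all $J$ and $0\leq i<p(J)$, are pairwise disjoint. Integrating \eqref{blocks} over $E_j\times W\times D(1)$, we obtain
$$\vol(W)\lambda_j\leq\frac1T\int_Z\log\|D\psi_j^T\|\,d\vol+2TB\pi\,\vol(W)|E_j|.$$
The integrand vanishes outside $\Omega$. Keeping $T$ fixed and letting $j\to\infty$ yields \eqref{exponent}, since $|E_j|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\varrho=2$. Choose $\beta:X\to[0,1]$ supported in $\{|w|\leq2\}$, vanishing over $E_1$, and equal to $1$ on $(E_1+\alpha)\times W_1$. For $f$ supported in $D(1/2)$, let $u_1=\phi_f$ and let $h_1$ be the time-one map of $\beta(x)f(y)$. This pair is adapted to $E_1$, with $p=1$. The number $S$ does not depend on $f$. So we can choose $f$ such that $\lambda$ in \eqref{exponent} is positive and as large as we wish.

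Transplant $\Omega$ to a neighbourhood of a free orbit in $M$ by \eqref{scaling}. Extend the $h_j$ by the identity and $\psi$ by $R_\alpha$. The periodic points of $R_\alpha$ are the fixed points of the action, and so (ii) follows from Proposition \ref{prop:limit}. By \S\ref{sec:model}, $\psi$ is Hamiltonian, and its Hofer distance to $\psi_j$ is at most $C\sum_{i\geq j}\|F_i\|_{C^0}$. This gives (iii). By \eqref{exponent} and the subadditive ergodic theorem, the integral of the largest Lyapunov exponent of $\psi$ is at least $c\lambda$, where $c>0$ does not depend on $f$. Pesin's formula, \cite{Pesin}, says that $h_{\vol}(\psi)$ is the integral of the sum of the positive Lyapunov exponents. Hence $h_{\topo}(\psi)\geq h_{\vol}(\psi)\geq c\lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigid}: Singular values and crossing energy}\label{sec:rigid}
In this section $\psi$ is a Hamiltonian diffeomorphism of a closed monotone symplectic manifold $M^{2n}$, and $\mu$ is an invariant probability measure. We fix a compatible almost complex structure $\mathsf J$ and use the associated metric and distance $d$.

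\subsection{The linearized orbit equation}
For $x\in M$ write $x_i=\psi^i(x)$ and $A_i=D\psi(x_i)$. For $k\geq1$ consider
$$\DD=\DD_{k,x}:\bigoplus_{i=0}^kT_{x_i}M\to\bigoplus_{i=1}^kT_{x_i}M,\qquad(\DD v)_i=v_i-A_{i-1}v_{i-1},$$
where both spaces carry the $\ell^2$-norm. The adjoint is $(\DD^*\xi)_i=\xi_i-A_i^*\xi_{i+1}$, with $\xi_0=\xi_{k+1}=0$. Let $\sigma_k(x)$ be the smallest of the $2nk$ singular values of $\DD^*$.
\begin{lem}\label{lem:thouless}
With $B=1+\max_M\|D\psi\|$,
$$\int_0^\infty\sup_{k\geq1}\frac{\mu\{\sigma_k<e^{-t}\}}{k+1}\,dt\leq2n\log B.$$
\end{lem}
\begin{proof}
Let $N$ be large, and let $n_N(x,t)$ be the number of singular values of $\DD_{N,x}^*$ that are less than $e^{-t}$. All singular values are at most $B$. Their product is at least $1$ by the Cauchy--Binet formula, because the restriction of $\DD_{N,x}$ to $\{v_0=0\}$ is unipotent. Summing over the singular values $\sigma$, we get
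\begin{align}\label{det}
\int_0^\infty n_N(x,t)\,dt=\sum\log^+(1/\sigma)\leq\sum\log^+\sigma\leq2nN\log B.
\end{align}
Fix $k$ and $t$, and consider the times $i=a(k+1)$ for $0\leq a<\lfloor N/(k+1)\rfloor$. Whenever $\sigma_k(x_i)<e^{-t}$, there is a unit vector $\xi$ supported on $\{i+1,\dots,i+k\}$ with $\|\DD_{N,x}^*\xi\|<e^{-t}$. Its image is supported on $\{i,\dots,i+k\}$. So these vectors are mutually orthogonal, and so are their images. By the min-max principle, their number is at most $n_N(x,t)$. The invariance of $\mu$ now gives
$$\liminf_{N\to\infty}\frac1N\int n_N(x,t)\,d\mu(x)\geq\frac{\mu\{\sigma_k<e^{-t}\}}{k+1}$$
for every $k$. The claim follows from \eqref{det} and Fatou's lemma.
\end{proof}
Next, we close up the linearized equation without losing much.
\begin{lem}\label{lem:closing}
There is a constant $C$, depending only on $n$, with the following property. If $0<\sigma\leq\min\{1,\sigma_k(x)\}$, then there is a linear symplectic map $P:T_{x_k}M\to T_xM$ with $\|P\|\leq C$ such that, for all $v$,
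\begin{align}\label{gap}
\|v\|\leq C\sigma^{-2}\big(\|\DD v\|+|v_0-Pv_k|\big).
\end{align}
\end{lem}
\begin{proof}
Let $v'\in\ker\DD$, and put $\xi_i=\mathsf Jv_i'$ for $1\leq i\leq k$. Since $A_i^*\mathsf JA_i=\mathsf J$, we have $\DD^*\xi=(-\mathsf Jv_0',0,\dots,0,\mathsf Jv_k')$. Hence
$$\|v'\|\leq2\sigma^{-1}(|v_0'|+|v_k'|).$$
In unitary frames, the pairs $(v_0',v_k')$ form a Lagrangian subspace of $(\R^{2n}\oplus\R^{2n},-\omega_{\mathrm{st}}\oplus\omega_{\mathrm{st}})$. Graphs of symplectic matrices form a non-empty open subset of the Lagrangian Grassmannian, so every Lagrangian subspace is transverse to one of them. The Grassmannian being compact, we can choose $P$ from a fixed finite set so that
$$|v_0'|+|v_k'|\leq C|v_0'-Pv_k'|\quad\text{for all }v'\in\ker\DD.$$
Write a general vector as $v=v'+v''$ with $v'\in\ker\DD$ and $v''\perp\ker\DD$. Then $\|v''\|\leq\sigma^{-1}\|\DD v\|$ and $|v_0'-Pv_k'|\leq|v_0-Pv_k|+C\|v''\|$. Together these inequalities give \eqref{gap}.
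\end{proof}

\subsection{A lower bound for the spectral norm}
\begin{prop}\label{prop:gamma}
Assume that $\mu$ is non-atomic, and let $\kappa>0$. There are $c,\kappa'>0$ such that the following holds for all $k\geq1$ and $0<\sigma\leq1$. If
$$\mu\{x\,|\,d(x,\psi^k(x))\geq\kappa\}\geq\kappa\quad\text{and}\quad\mu\{\sigma_k<\sigma\}<\kappa',$$
then $\gamma(\psi^k)\geq c\,\sigma^{16}k^{-8}$.
\end{prop}
\begin{proof}
\textit{Choices that do not depend on $k$ and $\sigma$.} Let $p\neq p'$ be points of $M$. A Hamiltonian diffeomorphism that sends $p'$ to $p$ does not fix $p$. After a small perturbation, we thus find a non-degenerate $g_0\in\Ham(M,\omega)$ and an open ball $O$ that contains $p$ and $g_0(p')$ and satisfies $g_0(\overline O)\cap\overline O=\emptyset$. Let $V$ be a compact neighbourhood of $(p,p')$ in $O\times g_0^{-1}(O)$. Cover the compact set $\{d\geq\kappa\}\subset M\times M$ by finitely many, say $N$, such sets $V$. Let $m$ be larger than twice the number of fixed points of each of the corresponding maps $g_0$, and put $\kappa'=\kappa/(2N)$. Since $\mu$ has no atoms, there is $\delta>0$ such that all balls of radius $\delta$ have measure less than $\kappa'/(2m)$.

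\textit{Closing up orbit segments.} Under the assumptions of the proposition, for one of the sets $V$ the points $x$ with $(x,\psi^k(x))\in V$ and $\sigma_k(x)\geq\sigma$ form a set of measure at least $\kappa'$. In that set we choose successively $x^1,\dots,x^m$ so that the points $x^a$, and also the points $\psi^k(x^a)$, are at mutual distance at least $\delta$. This is possible because each choice excludes a set of measure less than $\kappa'/m$. Let $P^a$ be the map that Lemma \ref{lem:closing} assigns to $x^a$.

The Hamiltonian diffeomorphisms with compact support in $O$ act transitively, and with smooth local sections, on $m$-tuples of symplectic frames at distinct points of $O$. So there is such a map $g_1$ for which $g=g_1g_0$ satisfies
$$g(\psi^k(x^a))=x^a,\qquad Dg(\psi^k(x^a))=P^a\qquad(1\leq a\leq m).$$
The prescribed data range in a compact set. Hence $g$ can be generated by a Hamiltonian whose $C^\infty$ bounds are independent of $k$ and $\sigma$. As $g_0$ displaces $\overline O$, the maps $g$ and $g_0$ have the same fixed points and agree near them. Thus $g$ is non-degenerate and $\#\Fix(g)<m/2$.

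Generate $g\psi^k$ by a Hamiltonian on $\R/(k+1)\Z\times M$, obtained by concatenating $k$ copies of a Hamiltonian for $\psi$ and the one for $g$, each reparametrized to vanish near integer times. By \eqref{gap}, the periodic orbits through $x^1,\dots,x^m$ are non-degenerate. Perturb the Hamiltonian away from these orbits, and perturb $\mathsf J$, so that the Floer data become non-degenerate and regular. Let $\varphi$ be the resulting diffeomorphism. The perturbations can be arbitrarily $C^\infty$-small, so the constants below are independent of them, and of $k$ and $\sigma$.

\textit{Crossing energy.} Let $x(t)$ be one of the $m$ orbits, and let $u$ be a Floer cylinder asymptotic to it at one end. Put
$$r(s)=\max_{0\leq i\leq k}d(u(s,i),x(i)).$$
Suppose that $E(u)$ is small. By the Floer equation, (B4), and Gronwall's inequality, on each interval $[i,i+1]$ the path $u(s,\cdot)$ stays within distance $CE(u)^{1/4}$ of the trajectory that starts at $u(s,i)$. If $r(s)$ is also small, write $u(s,i)=\exp_{x(i)}v_i$. By Taylor's formula, the components of $\DD v$ and the vector $v_0-Pv_k$ have length at most $C(E(u)^{1/4}+r(s)^2)$. By \eqref{gap}, there is therefore a constant $C_1\geq1$ such that
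\begin{align}\label{cross}
\frac{\sigma^2}k\,r(s)\leq C_1\big(E(u)^{1/4}+r(s)^2\big)\quad\text{whenever }E(u),r(s)\leq1/C_1.
\end{align}
We are free to enlarge $C_1$. Put $r_0=\sigma^2/(2C_1k)$, and assume that $E(u)<r_0^8$. Then \eqref{cross} excludes $r(s)=r_0$, and so $r(s)<r_0$ for all $s$. Applying \eqref{cross} to the trivial cylinder over the other asymptotic orbit of $u$, we see that this orbit is again $x(t)$. If $C_1$ is large enough, then $u(s,t)$ lies within the injectivity radius of $x(t)$ for all $(s,t)$. Hence $u$ is homotopic, relative to its ends, to the trivial cylinder, and $E(u)=0$.

\textit{Conclusion.} Let $\epsilon=r_0^8/2$. By the previous step, (B3), and (B1),
$$b_\epsilon(\varphi)\geq m/2>b_{\epsilon/2}(g).$$
So $\gamma(g^{-1}\varphi)\geq\epsilon/4$ by (B2). Letting the perturbation tend to zero gives $\gamma(\psi^k)\geq r_0^8/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
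Suppose that no subsequence of $\psi^{k_j}$ converges to the identity in $\mu$-measure. After omitting finitely many $j$, there is $\kappa>0$ such that $\mu\{x\,|\,d(x,\psi^{k_j}(x))\geq\kappa\}\geq\kappa$ for all $j$. The omission does not affect \eqref{divergent}, whose terms are finite. With $c$ and $\kappa'$ from Proposition \ref{prop:gamma}, put
$$t_j=\frac1{16}\log^+\frac c{2k_j^8\,\gamma(\psi^{k_j})}.$$
If $t_j>0$, then the conclusion of that proposition fails for $k=k_j$ and $\sigma=e^{-t_j}$. Hence $\mu\{\sigma_{k_j}<e^{-t_j}\}\geq\kappa'$. Since $k_{j+2}\geq2k_j$, every subsum of $\sum1/k_j$ is at most four times its first term. Therefore, for all $t\geq0$,
$$\sum_{j:\,t_j>t}\frac1{k_j}\leq\frac8{\kappa'}\sup_{k\geq1}\frac{\mu\{\sigma_k<e^{-t}\}}{k+1}.$$
Integrating over $t$ and using Lemma \ref{lem:thouless}, we get $\sum_jt_j/k_j<\infty$. As $\sum_j(1+\log k_j)/k_j<\infty$, this contradicts \eqref{divergent}.

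Along a subsequence that converges in measure to the identity, $\mu(\psi^{-k_j}(U)\triangle U)\to0$ for every measurable set $U$. Thus $\mu$ is not mixing, and for every finite partition $\mathcal P$,
$$h_\mu(\psi,\mathcal P)\leq H_\mu(\mathcal P\,|\,\psi^{-k_j}\mathcal P)\to0.$$
An ergodic measure with an atom is carried by a periodic orbit. So all ergodic measures have zero entropy, and $h_{\topo}(\psi)=0$ by the variational principle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
If $\alpha$ is Brjuno, apply Theorem \ref{thm:main} to the action given before Corollary \ref{cor:PR}. For the converse we use the following result of Ginzburg and G\"urel, \cite[\S5.1]{GG}. If $\psi$ is a pseudo-rotation of $\CP^n$ whose fixed points have mean indices $\Delta_0,\dots,\Delta_n\in\R/2(n+1)\Z$, then there is $C$ such that
$$\gamma(\psi^k)\leq C\max_i\Big\|\frac{k\Delta_i}{2(n+1)}\Big\|\quad\text{for all }k.$$
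If $\psi$ has frequency $\alpha$, then $e^{i\pi\Delta_l}$ is a power of $e^{2\pi i\alpha}$ for each $l$, that is, $\Delta_l\in2\Z+2\alpha\Z$. For $k_j=(n+1)q_j$ we get $\gamma(\psi^{k_j})\leq C/q_{j+1}$. If $\alpha$ is not Brjuno, then \eqref{divergent} holds, and $h_{\topo}(\psi)=0$ by Theorem~\ref{thm:rigid}.
\end{proof}

\section{Examples close to the identity and to periodic flows}\label{sec:flows}
In the construction of Section \ref{sec:construction}, only the first step is a large perturbation. To prove Theorem \ref{thm:flows}, we take a small angle and spread $u_1$ over half a turn of the circle.
\begin{prop}\label{prop:small}
Let $U$ be an invariant neighbourhood of $\TT\times\{0\}$ in $Z$, and let $\alpha_m$ be the number with continued fraction $[0;m,1,1,\dots]$. For all large $m$, the construction of Section \ref{sec:construction} with $\alpha=\alpha_m$ can be carried out with $\lambda>0$ and scaled into $U$ so that $\psi$ is the time-one map of $\alpha_mI+G^m_t$. Here $G^m$ is $1$-periodic in $t$, it is supported in the scaled set $\Omega$, and $G^m\to0$ in $C^\infty$ as $m\to\infty$.
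\end{prop}
\begin{proof}
All constants in this proof are independent of $m$. We have $q_1=m$ and $q_{\nu+1}\leq2q_\nu$ for $\nu\geq1$, so none of these indices is a jump. In the proof of Lemma \ref{lem:towers} take $Q_1=m$, and let $E_1$ be the arc of length $1/(2m)$ centred at $0$. Put $r_j=j+\lceil\log m\rceil$. Since $Q_j\geq m^{4^{j-1}}$, the estimates at the end of that proof and Lemma \ref{lem:step} (b) give
\begin{align}\label{smallsums}
S\leq C\,\frac{\log^2m}m,\qquad\sum_j\|F_j\|_{C^r}\leq\frac{C_r}m,
\end{align}
the second for each fixed $r$ and all large $m$.

Let $N=2\lceil\log^3m\rceil$. Fix the time-one map $v$ of an autonomous Hamiltonian supported in $D(1/4)$ with $\LL(v)\geq1+C_*\log10^3$. Starting from $u=\id$, apply Lemma \ref{lem:average} $N/2$ times with this $v$, $\rho=\delta=1/4$, and $\epsilon=10^{-3}$. We obtain
$$u_1=\phi_{f_N}\circ\dots\circ\phi_{f_1},\qquad\LL(u_1)\geq N/2,$$
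where the $f_l$ are supported in $D(1/2)$ and $\|f_l\|_{C^r}\leq C_r$. By \eqref{smallsums}, $\lambda>0$ for large $m$. Put $f_{2N+1-l}=-f_l$ for $1\leq l\leq N$.

We construct $h_1$ on the universal cover, where $\theta\in\R$. Let $a=1/(2N+1)$. Fix a smooth function $\tau:\R\to[0,1]$ that is $0$ on $(-\infty,-1/10]$ and $1$ on $[1/10,\infty)$. Fix also a cut-off function $\beta_0$ that is $1$ on $\{|w|\leq1\}$ and is supported in $\{|w|\leq2\}$. For $1\leq l\leq2N$, let $\Theta_l$ be the time-one map of
$$\tau(\theta/a-l)\,\beta_0(w/N^3)\,f_l(y),$$
and put $h_1=\Theta_{2N}\circ\dots\circ\Theta_1$. Each of these flows changes $\theta$ by $O(N^{-3})$. Together they change it by less than $a/10$, if $m$ is large. This has three consequences.
\begin{itemize}
\item $h_1=\id$ for $\theta\leq a/2$, where all the Hamiltonians vanish, and for $\theta\geq1-a/2$, where the factors cancel in pairs. The same holds if all $f_l$ are multiplied by $t\in[0,1]$. This gives a symplectic isotopy from the identity to $h_1$ with compact support in $(0,1)\times\R^{2n-1}$, and such an isotopy is Hamiltonian. So $h_1$ defines a Hamiltonian diffeomorphism of $Z$ supported in $\Omega$, with $\varrho=2N^3$.
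\item $h_1=\id\times u_1$ where $|\theta-1/2|\leq a/4$ and $|w|\leq2$. Since $1/m$ is much smaller than $a$, the pair $(h_1,u_1)$ is adapted to $E_1$ with $p=\lfloor m/2\rfloor$.
\item $I\circ h_1^{-1}=I\circ\Theta_l^{-1}$ where $|\theta-la|<2a/3$. Indeed, the factors with index greater than $l$ are the identity there. Those with index less than $l$ are applied in a region where their Hamiltonians do not depend on $\theta$, so they preserve $I$.
\end{itemize}
In the symplectic coordinates $(\theta/a,aI,w',y)$, the derivatives of each order of the Hamiltonian of $\Theta_l$ are bounded independently of $m$. Hence, by the last point, $\|I\circ h_1^{-1}-I\|_{C^r}\leq C_rN^{r+1}$.

Now $\psi_1$ is the time-one map of $\alpha_mI+\alpha_m(I\circ h_1^{-1}-I)$, where $\alpha_m<1/m$, and $\psi=\psi_1\circ\phi_{F_1}\circ\phi_{F_2}\circ\cdots$. The scaling \eqref{scaling} with $s=1/(CN^3)$ maps $\Omega$ into $U$. It multiplies the $C^r$-norms of Hamiltonians by at most $C_rN^{6r}$. Since $N$ grows only like a power of $\log m$, both $\|\alpha_m(I\circ h_1^{-1}-I)\|_{C^r}$ and $\sum_j\|F_j\|_{C^r}$ still tend to zero after scaling. So $R_{-\alpha_m}\psi$ is the endpoint of a Hamiltonian isotopy supported in the scaled set $\Omega$, whose Hamiltonian tends to zero in $C^\infty$. Reparametrize this isotopy to be constant near $t=0$ and $t=1$, and compose it with $R_{t\alpha_m}$. This gives $G^m$.
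\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flows}]
Part (a) follows from Proposition \ref{prop:small} by transplanting to $M$, as in the proof of Theorem \ref{thm:main}.

For (b) and (c) we use commuting Hamiltonians $H_0$ and $H_1$ that generate an effective $\TT^2$-action. On $\CC^d$, let
$$H_0=\pi\sum_{l=1}^d|z_l|^2,\qquad H_1=\pi\sum_{l=1}^dl|z_l|^2.$$
On the complement of the zero section in $T^*S^d$, let $H_0$ be the norm of the round metric whose great circles have length one. Let $H_1$ generate the lift of the circle action on $S^d\subset\R^{d+1}$ that rotates $\lceil d/2\rceil$ orthogonal planes with weights $1,\dots,\lceil d/2\rceil$, cf.\ \cite{Katok73,Ziller}.

For small irrational $\alpha$, the closed characteristics of $\{H_0+\alpha H_1=1\}$ are the one-dimensional $\TT^2$-orbits in it. In the first case these are the $d$ coordinate circles. In the second case they correspond to the oriented great circles that are invariant under the circle action. The weights being distinct, there are $2\lceil d/2\rceil$ of those.

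Choose a free $\TT^2$-orbit in $\{H_0=1\}$. By the equivariant normal form, it has a neighbourhood with symplectic coordinates $(t,H_0,z)\in\TT\times\R\times Z$ in which $H_1=I+\mathrm{const}$. Here $\dim Z=2d-2\geq4$. Apply Proposition \ref{prop:small} with a sufficiently small $U$, and let $\Sigma_m$ be the hypersurface given by
$$H_0+\alpha_mH_1+G^m_t(z)=1$$
in this neighbourhood, and by $H_0+\alpha_mH_1=1$ elsewhere. As $m\to\infty$, $\Sigma_m$ converges in $C^\infty$ to $\{H_0=1\}$. So for large $m$ it is strictly convex in the first case, and it is the unit co-sphere bundle of a Finsler metric in the second.

The part of $\Sigma_m$ on which $z$ lies in the scaled set $\Omega$ is compact and invariant under the Reeb flow. It has $\{t=0\}$ as a global section, with return map $\psi$. By Proposition \ref{prop:limit}, this part contains no closed characteristic. By \eqref{exponent} and Pesin's formula, the return map has positive entropy, and hence so does the flow. All one-dimensional $\TT^2$-orbits lie in the remaining part of $\Sigma_m$, where nothing was changed. This proves (b) and (c).
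\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} D.~V. Anosov and A.~B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \textit{Trudy Moskov. Mat. Ob\v{s}\v{c}.} 23 (1970), 3--36.
\bibitem{AB} A. Avila and J. Bochi, A formula with some applications to the theory of Lyapunov exponents, \textit{Israel J. Math.} 131 (2002), 125--137.
\bibitem{AFK} A. Avila, B. Fayad, and R. Krikorian, A KAM scheme for $\mathrm{SL}(2,\R)$ cocycles with Liouvillean frequencies, \textit{Geom. Funct. Anal.} 21 (2011), 1001--1019.
\bibitem{AFLXZ} A. Avila, B. Fayad, P. Le Calvez, D. Xu, and Z. Zhang, On mixing diffeomorphisms of the disc, \textit{Invent. Math.} 220 (2020), 673--714.
\bibitem{Bramham} B. Bramham, Pseudo-rotations with sufficiently Liouvillean rotation number are $C^0$-rigid, \textit{Invent. Math.} 199 (2015), 561--580.
\bibitem{Cineli} E. \c{C}ineli, A generalized pseudo-rotation with positive topological entropy, arXiv:2310.14761.
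\bibitem{CGG_barcode} E. \c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel, Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective, \textit{Math. Z.} 308 (2024); arXiv:2111.03983.
\bibitem{CGG_growth} E. \c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel, On the growth of the Floer barcode, arXiv:2207.03613.
\bibitem{CGGM_survey} E. \c{C}ineli, V.~L. Ginzburg, B.~Z. G\"urel, and M. Mazzucchelli, Topics in symplectic dynamics: barcode entropy, arXiv:2605.25965.
\bibitem{CS} W. Craig and B. Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, \textit{Comm. Math. Phys.} 90 (1983), 207--218.
\bibitem{GG} V.~L. Ginzburg and B.~Z. G\"urel, Hamiltonian pseudo-rotations of projective spaces, \textit{Invent. Math.} 214 (2018), 1081--1130.
\bibitem{GS} V. Guillemin and S. Sternberg, \textit{Symplectic Techniques in Physics}, Cambridge University Press, 1984.
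\bibitem{Herman79} M.~R. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \textit{Publ. Math. IH\'ES} 49 (1979), 5--233.
\bibitem{Herman81} M.~R. Herman, Construction d'un diff\'eomorphisme minimal d'entropie topologique non nulle, \textit{Ergodic Theory Dynam. Systems} 1 (1981), 65--76.
\bibitem{Herman83} M.~R. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, \textit{Comment. Math. Helv.} 58 (1983), 453--502.
\bibitem{JS} D. Joksimovi\'c and S. Seyfaddini, A H\"older-type inequality for the $C^0$ distance and Anosov--Katok pseudo-rotations, arXiv:2207.11813.
\bibitem{Katok73} A.~B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, \textit{Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973), 539--576.
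\bibitem{Katok80} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \textit{Publ. Math. IH\'ES} 51 (1980), 137--173.
\bibitem{KS} A. Kislev and E. Shelukhin, Bounds on spectral norms and barcodes, \textit{Geom. Topol.} 25 (2021), 3257--3350.
\bibitem{LRS} F. Le Roux and S. Seyfaddini, The Anosov--Katok method and pseudo-rotations in symplectic dynamics, \textit{J. Fixed Point Theory Appl.} 24 (2022), Paper No.~36.
\bibitem{Meiwes} M. Meiwes, On the barcode entropy of Lagrangian submanifolds, arXiv:2401.07034.
\bibitem{Pesin} Ya.~B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \textit{Russian Math. Surveys} 32 (1977), no.~4, 55--114.
\bibitem{Salamon} D. Salamon, Lectures on Floer homology, in \textit{Symplectic Geometry and Topology}, IAS/Park City Math. Ser. 7, Amer. Math. Soc., 1999, 143--229.
\bibitem{UZ} M. Usher and J. Zhang, Persistent homology and Floer--Novikov theory, \textit{Geom. Topol.} 20 (2016), 3333--3430.
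\bibitem{WY} Y. Wang and J. You, Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles, \textit{Duke Math. J.} 162 (2013), 2363--2412.
\bibitem{Young} L.-S. Young, Lyapunov exponents for some quasi-periodic cocycles, \textit{Ergodic Theory Dynam. Systems} 17 (1997), 483--504.
\bibitem{Ziller} W. Ziller, Geometry of the Katok examples, \textit{Ergodic Theory Dynam. Systems} 3 (1983), 135--157.
\end{thebibliography}
\end{document}
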